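\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=1.1in,bottom=1.3in,left=1.3in,right=1.3in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{construction}[theorem]{Construction}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}

\title{The word problem in diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
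\maketitle

\begin{abstract}
We show that the group $\Diff^\infty_c(M)$ has a finitely presented subgroup with unsolvable word problem, for every manifold $M$ of dimension at least four. More precisely, every recursively enumerable Turing degree is the degree of the word problem of such a subgroup. It follows that there is a finitely presented group that acts faithfully and smoothly on $S^4$, but has no faithful action by computable homeomorphisms on any sphere.

\medskip
\noindent MSC classes: 20F10, 20F05, 37C85, 57S25
\end{abstract}

\section{Introduction}

By the theorem of Novikov and Boone \cite{Novikov, Boone}, there are finitely presented groups whose word problem no algorithm can solve. Such groups cannot act faithfully by linear or birational transformations: the word problem is solvable in all finitely generated linear groups (Rabin \cite{Rabin}) and in all finitely generated subgroups of Cremona groups (Cornulier \cite{Cornulier}). A recurring theme of the Zimmer program is to decide which properties of linear groups persist for groups of diffeomorphisms of compact manifolds, see \cite{Fisher}. This paper treats the case of the word problem.

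\begin{question} \label{main-q}
Let $M$ be a compact manifold. Does every finitely presented subgroup of $\Diff^\infty(M)$ have solvable word problem?
\end{question}

The other classical decision problems are known to be unsolvable in this setting. Bridson \cite{Bridson} proved this for the conjugacy, membership and isomorphism problems among finitely presented subgroups of right-angled Artin groups, and these act faithfully and smoothly on the sphere and the disc by work of Kapovich \cite{Kapovich} and Kim--Koberda \cite{KK}. Since these examples are linear, they say nothing about Question \ref{main-q}. For actions by homeomorphisms the answer is negative: Bludov and Glass \cite{BG} constructed a finitely presented right-orderable group with unsolvable word problem, and any such group embeds in $\Homeo(S^1)$. To our knowledge, Question \ref{main-q} has remained open even with $C^1$ in place of $C^\infty$.

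We answer it in the negative. Write $\Diff^\infty_c(M)$ for the group of compactly supported diffeomorphisms of $M$.

\begin{theorem} \label{main-thm}
Let $E \subset \N$ be a recursively enumerable set. There is a finitely presented group $G$ whose word problem is Turing equivalent to $E$, and which embeds in $\Diff^\infty_c(M)$ for every smooth manifold $M$ with $\dim(M) \geq 4$.

In particular, each of these diffeomorphism groups has a finitely presented subgroup with unsolvable word problem.
\end{theorem}

The trivial words of a finitely presented group form a recursively enumerable set, so no other degrees can occur. Call a homeomorphism of $S^n$ \emph{computable} if it and its inverse can be evaluated by an algorithm to any required precision. If a finitely generated group acts faithfully by such maps, one can enumerate its nontrivial words by testing them on the rational points of the sphere. This gives the following consequence.

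\begin{corollary}
There is a finitely presented group that acts faithfully on $S^4$ by $C^\infty$ diffeomorphisms, but does not act faithfully on any sphere by computable homeomorphisms.
\end{corollary}

The difficulty in Theorem \ref{main-thm} lies in the finite presentation, as the next example shows.

\begin{example}[Finitely generated groups] \label{fg-ex}
Let $f \in \Diff^\infty_c(\R)$, let $Z$ be an open interval whose images under the powers of $f$ are disjoint, and let $a \neq \id$ be supported in $Z$. Choose $b_n$ supported in $Z$ and not commuting with $a$. If $b_n \to \id$ fast enough, then $b = \prod_{n \in E} f^n b_n f^{-n}$ is smooth, and $a$ commutes with $f^{-n} b f^n$ exactly when $n \notin E$. So $\langle a, b, f \rangle$ has unsolvable word problem whenever $E$ is not recursive.
\end{example}

Even when a group of diffeomorphisms is recursively presented, Higman's embedding theorem gives no smooth action of the finitely presented group that it produces. The table records where subgroups with unsolvable word problem exist.

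\begin{center}
\begin{tabular}{|l|l|l|}
\hline
 & Finitely generated & Finitely presented \\ \hline
Linear and Cremona groups & no \cite{Rabin, Cornulier} & no \\ \hline
$\Homeo(S^1)$ & yes & yes \cite{BG} \\ \hline
$\Diff^\infty_c(M)$, $1 \leq \dim(M) \leq 3$ & yes & ? \\ \hline
$\Diff^\infty_c(M)$, $\dim(M) \geq 4$ & yes & yes (Theorem \ref{main-thm}) \\ \hline
\end{tabular}
\end{center}

\paragraph{Method and related work.}
As in Example \ref{fg-ex}, an infinite product of rapidly decaying diffeomorphisms with disjoint supports stores a whole sequence in one element. This device is used by Avila \cite{Avila} and by Le Roux and Mann \cite[\S 3]{LM} to place countably many diffeomorphisms in a finitely generated group. Here it is applied to relations: one relation between infinite products forces infinitely many relations between their factors, up to central errors. We remove the errors by means of dilations, in the spirit of Abels' work on solvable groups \cite{Abels}.

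Several other known ideas enter the proof. The infinite products are organized by a Thompson group with self-similar labels, of the kind introduced by Scott, R\"over and Nekrashevych \cite{Scott, Rover, Nek}, which we smooth in the manner of Ghys and Sergiescu \cite{GS}. The labels have presentations generated by substitutions, as in \cite{Bartholdi}, and one step is an induction due to Baumslag \cite{Baumslag}. Undecidability comes from register machines, as in Kharlampovich's solvable groups \cite{Kh}, through their arithmetic encoding by Minsky and Conway \cite{Minsky, Conway}.

\paragraph{Contents and outline of paper.}
Section \ref{thompson-sec} attaches a group $G$ to a finite system of groups and homomorphisms, and gives a criterion for $G$ to be finitely presented. In Section \ref{heis-sec} we build a system that satisfies the criterion and encodes the set $E$. Section \ref{smooth-sec} constructs the smooth action and completes the proof of Theorem \ref{main-thm}. Throughout, $\N = \{0,1,2,\dots\}$ and $[g,h] = ghg^{-1}h^{-1}$.

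\section{Finite presentability for labeled Thompson groups} \label{thompson-sec}

The goal of this section is Proposition \ref{fp-prop}, which embeds certain infinitely presented groups in a finitely presented one. We need to keep five kinds of labels apart, and for this reason we work in base $6$.

Let $F$ be the group of increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints, all in $\Z[1/6]$, and with slopes powers of $6$. Let $X = \Z[1/6] \cap (0,1)$. The \emph{type} of a point of $X$ is its image under the ring homomorphism $\Z[1/6] \to \Z/5$. We use the following standard facts.

\begin{theorem}[see {\cite[\S 4]{Brown}} and \cite{BS}] \label{F-thm}
\mbox{}
\begin{enumerate}
\item $F$ is finitely presented.
\item For $p < p'$ in $X \cup \{0,1\}$, the subgroup of elements of $F$ supported on $[p,p']$ is isomorphic to $F$.
\item Two increasing $n$-tuples in $X$ lie in the same $F$-orbit if and only if corresponding entries have the same type.
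\end{enumerate}
\end{theorem}

For a finite word $u$ in the digits $0, \dots, 5$, let $p_u$ be the number with base $6$ expansion $0.u$, and let $I_u = (p_u, p_u + 6^{-|u|})$. A \emph{place} is either a point of $X$, or an interval $I_u$ with both endpoints in $X$. The type of $I_u$ is that of $p_u$. Thus, if $I_u$ has type $i$, then $I_{uj}$ and $p_{uj}$ have type $i+j$.

Say that $f \in F$ is \emph{regular} on a place $\alpha$ if $\alpha$ is a point, or if $f$ maps $\alpha$ affinely onto some $I_v$. By Theorem \ref{F-thm}, any two interval places of the same type are related by a regular element, and so are any two points of the same type. Likewise, up to elements regular on both, there are only finitely many pairs of disjoint places. The pointwise stabilizer of a place is finitely generated.

\begin{definition}
A \emph{system} consists of finitely generated groups $W_i$, $i \in \Z/5$, and homomorphisms $\varphi_j : W_i \to W_{i+j}$ for each $i$ and each digit $0 \leq j \leq 5$. For a word $w = j_1 \dots j_n$ we write $\varphi_w = \varphi_{j_n} \circ \dots \circ \varphi_{j_1}$. We also put $\psi_j = \varphi_j$ for $1 \leq j \leq 4$, and $\psi_5 = \id$.
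\end{definition}

\begin{construction} \label{G-con}
Given a system, consider the group of all functions that assign to each $p \in X$ an element of $W_i$, where $i$ is the type of $p$. The group $F$ acts on it by permuting coordinates.

For a place $\alpha$ of type $i$ and $\gamma \in W_i$, define such a function $\gamma[\alpha]$, trivial outside $\alpha$, as follows. If $\alpha$ is a point, its value there is $\gamma$. If $\alpha = I_u$, then each point of $X \cap I_u$ is uniquely of the form $p_{uwj}$ with $1 \leq j \leq 5$, and the value at this point is $\psi_j \varphi_w(\gamma)$. The map $\gamma \mapsto \gamma[\alpha]$ is a homomorphism. It is injective, since $\gamma[I_u]$ takes the value $\gamma$ at $p_{u5}$. The definitions give
\begin{align}
f\, \gamma[\alpha]\, f^{-1} &= \gamma[f\alpha] \quad \text{if $f$ is regular on $\alpha$,} \label{r1}\\
\gamma[\alpha]\, \gamma'[\beta] &= \gamma'[\beta]\, \gamma[\alpha] \quad \text{if $\alpha \cap \beta = \emptyset$,} \label{r2}\\
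\gamma[I_u] &= \prod_{j=0}^5 (\varphi_j \gamma)[I_{uj}] \ \prod_{j=1}^5 (\psi_j \gamma)[p_{uj}]. \label{r3}
\end{align}
Let $L$ be the group generated by all the $\gamma[\alpha]$. Each $f \in F$ is regular on all sufficiently short intervals $I_u$, so $F$ normalizes $L$ by \eqref{r1} and \eqref{r3}. The \emph{group of the system} is $G = L \rtimes F$.
\end{construction}

Using only \eqref{r1}--\eqref{r3}, any product of elements of $F$ and elements $\gamma[\alpha]$ can be put in the form
\begin{equation} \label{nf}
\gamma_1[\alpha_1] \cdots \gamma_n[\alpha_n] \, f, \qquad \alpha_1, \dots, \alpha_n \text{ pairwise disjoint}.
\end{equation}
Indeed, one moves the elements of $F$ to the right, subdividing by \eqref{r3} when necessary, and then subdivides until any two places that occur are equal or disjoint. The element \eqref{nf} is trivial if and only if $f$ and all the $\gamma_k$ are trivial. The procedure is effective, and the word problem of $F$ is solvable by composing piecewise linear maps. Since each $W_i$ embeds in $G$, we obtain the following.

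\begin{lemma} \label{wp-lem}
If $G$ is finitely generated, its word problem is Turing equivalent to the join of the word problems of the groups $W_i$. \qed
\end{lemma}

Now write $W_i = \widehat W_i / K_i$, with $\widehat W_i$ free of finite rank, and lift the maps $\varphi_j$ to homomorphisms $\widehat\varphi_j : \widehat W_i \to \widehat W_{i+j}$.

\begin{proposition}[Criterion for finite presentability] \label{fp-prop}
Suppose that there are finite sets $\Sigma_i \subset K_i$ with the following properties.
\begin{enumerate}
\item[(a)] If $K'_i \subset \widehat W_i$ are normal subgroups with $\Sigma_i \subset K'_i$ and $\widehat\varphi_j(K'_i) \subset K'_{i+j}$ for all $i,j$, then $K_i \subset K'_i$ for all $i$.
\item[(b)] $\Sigma_i$ generates the abelian group $K_i / [K_i, \widehat W_i]$.
\end{enumerate}
Then $G$ is finitely presented.
\end{proposition}

\begin{proof}
Let $P$ be the group generated by $F$ and by symbols $s[\alpha]$, where $\alpha$ is a place, of type $i$ say, and $s$ is a free generator of $\widehat W_i$. The notation $\gamma[\alpha]$ extends multiplicatively to all $\gamma \in \widehat W_i$. As relations we take those of $F$, the relations \eqref{r1}--\eqref{r3} for free generators, with $\widehat\varphi_j$ in place of $\varphi_j$, and
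\begin{equation} \label{r4}
r[\alpha] = 1 \quad \text{for $r \in \Sigma_i$ and $\alpha$ of type $i$.}
\end{equation}
Then \eqref{r1}--\eqref{r3} hold in $P$ for all elements of the free groups, and $P$ surjects onto $G$.

We first check that $P$ is finitely presented. Choose one point and one interval place of each type. For each chosen $\alpha$, finitely many relations express that the $s[\alpha]$ commute with the pointwise stabilizer of $\alpha$. Given these, the formula $s[f\alpha] = f s[\alpha] f^{-1}$, for $f$ regular on $\alpha$, defines all the other symbols unambiguously, and \eqref{r1} follows. Modulo \eqref{r1}, the relations \eqref{r2}, \eqref{r3} and \eqref{r4} fall into finitely many conjugacy classes.

It remains to show that $P \to G$ is injective. Every element of $P$ has the form \eqref{nf}, so it is enough to prove that $r[\alpha] = 1$ in $P$ for all $r \in K_i$ and all $\alpha$ of type $i$. Let $\widehat L$ be the subgroup of $P$ generated by the symbols $s[\alpha]$. It is normal, by \eqref{r1} and \eqref{r3}.

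Suppose that $r[I_u]$ is central in $\widehat L$. We claim that each factor $r'[\alpha]$ in its expansion \eqref{r3} is central too. If $\beta$ is disjoint from $\alpha$, then $s[\beta]$ commutes with $r'[\alpha]$ by \eqref{r2}. If $\beta \subset \alpha$, then $s[\beta]$ commutes with $r[I_u]$ and with all the other factors, hence with $r'[\alpha]$. Otherwise $\beta$ is an interval containing $\alpha$, and repeated use of \eqref{r3} writes $s[\beta]$ in terms of generators of the first two kinds. This proves the claim.

Let $K'_i$ be the normal subgroup of those $r \in \widehat W_i$ for which $r[I]$ is central in $\widehat L$, where $I$ is an interval place of type $i$. By \eqref{r1}, it does not depend on $I$. It contains $\Sigma_i$, and the claim gives $\widehat\varphi_j(K'_i) \subset K'_{i+j}$. So $K_i \subset K'_i$ by (a). Applying the claim to the factor $r[p_{u5}]$, and using \eqref{r1} again, we see that $r[\alpha]$ is central in $\widehat L$ for every $r \in K_i$ and every place $\alpha$ of type $i$. The homomorphism $r \mapsto r[\alpha]$ therefore kills $[K_i, \widehat W_i]$. It also kills $\Sigma_i$, so it kills $K_i$ by (b).
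\end{proof}

\section{Undecidability for groups of Heisenberg type} \label{heis-sec}

In this section we construct a system to which Proposition \ref{fp-prop} applies, and whose last group has a word problem equivalent to $E$.

\subsection{Two families of groups}

Let $k = \Z[1/30]$ and $R = k[x^{\pm 1}]$. Let $A \cong \Z^4$ be the free abelian group on $x, d_2, d_3, d_5$. Each of our groups is a semidirect product $W = N \rtimes A$. It is generated by $A$ and a finite set of \emph{letters} in $N$, each with a \emph{weight} equal to $1$ or $2$.

\begin{definition}
Let $S$ be a finite set with weights $w: S \to \{1,2\}$. The associated group of \emph{abelian type} has $N = R^S$, where $x$ acts by multiplication, and $d_p$ multiplies the summand $Rs$ by $p^{w(s)}$. Its letters are the elements of $S$.
\end{definition}

\begin{definition}
Let $S$ be a finite set and $\sim$ an equivalence relation on $S \times \N$. The module $B = R^S$ has the $k$-basis $v_{s,n} = (2x)^n s$, for $s \in S$ and $n \in \Z$. Let $\Lambda$ be the $k$-span of the differences $v_{s,n} - v_{s',n'}$ with $(s,n) \sim (s',n')$. Note that $\Lambda$ need not be invariant under $x$.

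Let $C = \bigoplus_{i \in \Z} B/\Lambda$, made into an $R$-module by $(xc)_i = c_{i-1}$. For $a = \sum a_i x^i \in R$ and $b \in B$, define $\langle a, b \rangle \in C$ by
$$\langle a, b \rangle_i = a_i\, x^{-i} b \mod \Lambda,$$
so that $\langle xa, xb \rangle = x \langle a, b \rangle$. The group of \emph{Heisenberg type} $W(S, \sim)$ has $N = R \times B \times C$, with multiplication
$$(a,b,c)(a',b',c') = (a+a',\ b+b',\ c+c'+\langle a, b' \rangle),$$
and with $x(a,b,c) = (xa,xb,xc)$ and $d_p(a,b,c) = (pa,pb,p^2c)$. Its letters are $z = (1,0,0)$ and the elements $s = (0,s,0)$ for $s \in S$, all of weight $1$.
\end{definition}

We identify $B$ with the subgroup $0 \times B \times 0$. The commutator $[z,b]$ is the element of $C$ whose only nonzero entry is $b \bmod \Lambda$, in position $0$. In particular, for $n, n' \geq 0$,
\begin{equation} \label{detect}
[z, v_{s,n}] = [z, v_{s',n'}] \iff (s,n) \sim (s',n').
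\end{equation}
Conversely, a word can be multiplied out in coordinates, and to test membership in $\Lambda$ one only needs to know $\sim$. So the word problem of $W(S, \sim)$ is Turing equivalent to $\sim$.

An $R$-linear map $\beta : B \to B'$ with $\beta(\Lambda) \subset \Lambda'$ \emph{induces} a homomorphism between two groups of Heisenberg type. It is the identity on $A$, and sends $(a,b,c)$ to $(a, \beta b, (\beta c_i)_i)$.

For a letter $s$, call the elements $s^{(n)} = x^n s x^{-n}$ its \emph{translates}. In both families the following finitely many \emph{standard relations} hold: the generators of $A$ commute, and
$$d_p\, s\, d_p^{-1} = s^{\,p^{w}} \quad \text{for each letter $s$ of weight $w$, and $p = 2,3,5$.}$$

\begin{lemma}[Presentations] \label{pres-lem}
A group of abelian type is presented by the standard relations and the commutation of all translates of letters. The group $W(S, \sim)$ is presented by the standard relations together with the following.
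\begin{enumerate}
\item[(i)] The translates of $z$ commute with each other, and so do the translates of elements of $S$.
\item[(ii)] Each $[z^{(m)}, s^{(n)}]$, for $s \in S$, commutes with all translates of letters.
\item[(iii)] $[z, v_{s,n}] = [z, v_{s',n'}]$ for a set of pairs generating $\sim$, where $v_{s,n}$ is the word $(s^{(n)})^{2^n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be any group on the same generators as $W$, which satisfies the standard relations and maps onto $W$ by the identity on generators. Let $Q_0$ be the subgroup generated by the translates of letters. The kernel of $Q \to W$ lies in the normal closure of the letters. By the standard relations, this normal closure is the increasing union of the groups $d^{-n} Q_0 d^n$, where $d = d_2d_3d_5$. Hence
\begin{equation} \label{Q0}
Q \to W \text{ is injective as soon as it is injective on } Q_0.
\end{equation}

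Take for $Q$ the group with the stated presentation. In the abelian case, $Q_0$ is abelian and its generators have $\Z$-independent images, so we are done. In the Heisenberg case, suppose first that $\sim$ is equality, so that $\Lambda = 0$. By (i) and (ii), an element of $Q_0$ is a product of powers of the $z^{(m)}$, followed by powers of the $s^{(n)}$, followed by powers of the $[z^{(m)}, s^{(n)}]$. These three families are independent in $R$, $B$ and $C$ respectively, so the element is trivial if its image is. For general $\sim$, the kernel of $W(S,=) \to W(S,\sim)$ is $\bigoplus_i \Lambda$. This is the normal closure of the relations (iii), because $x$ shifts the summands and the numbers $p^{\pm 2}$ generate the ring $k$.
\end{proof}

The next lemma explains the presence of the dilations $d_p$.

\begin{lemma}[Central extensions] \label{central-lem}
Let $W = \widehat W/K$ be of abelian or Heisenberg type, where $\widehat W$ is free on the generators of $A$ and the letters. Then the standard relations generate $K/[K, \widehat W]$.
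\end{lemma}

\begin{proof}
Let $Q$ be the quotient of $\widehat W$ by $[K, \widehat W]$ and the standard relations. The kernel of $Q \to W$ is central, and we must show that it is trivial. We use \eqref{Q0} and the fact that
$$\gcd(2^n - 1,\ 3^n - 1,\ 5^n - 1) = 1 \quad \text{for } 1 \leq n \leq 4.$$

In the abelian case, let $\zeta$ be the commutator of two translates of letters, of weights $w$ and $w'$. Since $\zeta$ is central, $\zeta = d_p \zeta d_p^{-1} = \zeta^{\,p^{w+w'}}$ for $p = 2,3,5$. So $\zeta = 1$, and Lemma \ref{pres-lem} gives $Q = W$.

In the Heisenberg case, $Q_0$ is nilpotent of class at most $3$. Conjugation by $d_p$ raises each generator of $Q_0$ to the power $p$, so it multiplies the $n$th quotient of the lower central series by $p^n$. A nontrivial element of $Q_0$ in the kernel would have a nonzero image in the $n$th quotient for some $n \leq 3$. As the element is central in $Q$, this image would be killed by $p^n - 1$ for $p = 2,3,5$, which is impossible.
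\end{proof}

\subsection{The system}

We use the encoding of machines by piecewise affine maps of the integers from \cite{Minsky, Conway}. A short proof is included, since we need to control all orbits.

\begin{lemma} \label{machine-lem}
Let $E \subset \N$ be recursively enumerable. There are integers $q \geq 1$ and $a_r, b_r \geq 0$, for $0 \leq r < q$, with the following property. If $T: \N \to \N$ is defined by $T(qj + r) = a_r j + b_r$, then the equivalence relation $\sim_T$ generated by $n \sim_T T(n)$ is Turing equivalent to $E$.
\end{lemma}

\begin{proof}
Write $E = \{m : \Pi(m,j) \text{ for some } j\}$, where $\Pi$ is a primitive recursive predicate and $\Pi(m,j)$ implies $\Pi(m,j+1)$. Primitive recursive functions are computed by loop programs \cite{MR}. Implement such a program on a register machine, giving each loop a counter that its body does not touch. By induction on the nesting of loops, it then terminates from any line and any contents of the registers.

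Consider the machine that repeats the following cycle: evaluate $\Pi(m,j)$, leaving $m$ and $j$ unchanged; halt if it holds; otherwise add $1$ to $j$ and empty the auxiliary registers. A \emph{checkpoint} is a configuration at the start of the cycle with empty auxiliary registers. From any configuration, the machine halts or reaches a checkpoint. From the checkpoint $(m,j)$, it halts if and only if $m \in E$.

Assign distinct primes to the lines and the registers. Encode a configuration by the product of the prime of the current line, the register primes raised to the contents of the registers, and an arbitrary positive integer $c$ prime to all of these. Let $T$ perform one step of the machine, keeping $c$ fixed. Put $T(n) = 0$ if $n$ encodes a halting configuration or encodes nothing. If $q$ is the square of the product of all our primes, then on each residue class mod $q$, the map $T$ is multiplication by a nonnegative rational number. So it has the required form.

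Two integers are equivalent exactly when their forward orbits meet. By iterating $T$, each integer is effectively brought to $0$ or to a checkpoint $(m,j,c)$. The latter is equivalent to $0$ if and only if $m \in E$. It is equivalent to $(m',j',c')$ if and only if $m, m' \in E$ or $(m,c) = (m',c')$.
\end{proof}

\begin{construction} \label{system-con}
Fix $T$ as in Lemma \ref{machine-lem}. Let $S = \{e_r, e'_r : 0 \leq r < q\}$, and let $S_2$ be a set of symbols $c_{s,\epsilon}$, for $s \in S$ and $\epsilon \in \{0,1\}$. We define five groups $W_i = N_i \rtimes A$, each with an endomorphism $\theta$. All the maps below are the identity on $A$.
\begin{itemize}
\item $W_0$ and $W_1$ are of abelian type, with letters $\{z\} \cup S_2$ and $S \cup S_2$ respectively. The letters in $S_2$ have weight $2$, the others have weight $1$, and $\theta$ multiplies $N_i$ by $1+x$.
\item $W_2 = W(S,=)$, and $\theta$ is induced by multiplication by $x + x^{-1}$ on $B$.
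\item $W_3 = W(S, \sim)$, where $\sim$ is generated by $(e_r, qj) \sim (e'_r, a_r j)$ for $0 \leq r < q$ and $j \geq 0$. Here $\theta$ is induced by $e_r \mapsto (2x)^q e_r$ and $e'_r \mapsto (2x)^{a_r} e'_r$. This map replaces $j$ by $j+1$, so it preserves $\Lambda$.
\item $W_4 = W(\{e\}, \sim_T)$, and $\theta = \id$.
\end{itemize}
There are four \emph{arrows} between these groups.
\begin{itemize}
\item $\varphi_2 : W_0 \to W_2$ and $\varphi_1 : W_1 \to W_2$ send each letter of weight $1$ to the letter of the same name, and send $c_{s,\epsilon}$ to $[z, s^{(\epsilon)}]$. They are extended $R$-linearly, with values in the abelian subgroups $R \times 0 \times C$ and $0 \times B \times C$ of $N_2$ respectively.
\item $\varphi_1 : W_2 \to W_3$ is the quotient map.
\item $\varphi_1 : W_3 \to W_4$ is induced by $e_r \mapsto (2x)^r e$ and $e'_r \mapsto (2x)^{b_r} e$. It sends $v_{e_r, qj} - v_{e'_r, a_r j}$ to $v_{e,n} - v_{e,T(n)}$, where $n = qj+r$, so it is well defined.
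\end{itemize}
Every other map $\varphi_j$ with $j \geq 1$ is the projection onto $A$. Finally, $\varphi_0(\gamma) = d_2^{-D}\, \theta(\gamma)\, d_2^{D}$, where $D$ is a large integer to be chosen in Section \ref{smooth-sec}.
\end{construction}

\begin{proposition} \label{system-prop}
For any value of $D$, the group $G$ of this system is finitely presented, and its word problem is Turing equivalent to $E$.
\end{proposition}

\begin{proof}
Lift all the maps to the free groups by the evident words, fixing the generators of $A$. Let $\Sigma_i$ consist of the standard relations, together with
\begin{align*}
&[s,t] = [s, t^{(1)}] = 1 \text{ for all letters } s,t, && \text{if } i = 0,1,\\
&[z, e_r] = [z, e'_r] \text{ for all } r, && \text{if } i = 3.
\end{align*}
Condition (b) of Proposition \ref{fp-prop} holds by Lemma \ref{central-lem}. For (a), let $K'_i$ be as in that condition, and put $Q_i = \widehat W_i / K'_i$. The arrows descend to homomorphisms between the $Q_i$. So does $\theta$, which differs from $\varphi_0$ by a conjugation. We check in turn that each $Q_i$ satisfies the relations of Lemma \ref{pres-lem}.

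\medskip
\noindent \textit{The groups $Q_0$ and $Q_1$.} This is Baumslag's induction \cite{Baumslag}. Suppose that any two translates $s^{(m)}$, $t^{(m')}$ with $|m - m'| \leq n$ commute, as is the case for $n=1$. Applying $\theta$ to $[s, t^{(n)}] = 1$ gives
$$[\, s\, s^{(1)},\ t^{(n)} t^{(n+1)} \,] = 1.$$
Any two of these four elements are known to commute, except for $s$ and $t^{(n+1)}$. So these commute as well.

\medskip
\noindent \textit{The group $Q_2$.} The arrows from $Q_0$ and $Q_1$ give (i), and show that each $[z, s^{(\epsilon)}]$, for $\epsilon \in \{0,1\}$, commutes with all translates of letters. Let $B_0 \subset Q_2$ be the abelian group generated by the translates of $S$. It is a $\Z[x^{\pm 1}]$-module on which $\theta$ acts as $y = x + x^{-1}$. Since $1$ and $x$ generate $\Z[x^{\pm 1}]$ as a $\Z[y]$-module, $B_0$ is generated as a group by the elements $y^n s^{(\epsilon)}$, with $n \geq 0$. Applying $\theta^n$, we find that
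\begin{equation} \label{yn}
[z, y^n s^{(\epsilon)}] \text{ commutes with the translates of $z$, and with } y^n B_0.
\end{equation}

Let $b = y^n s^{(\epsilon)}$ and $b' = y^m t^{(\epsilon')}$ be two of these generators. We claim that $[z,b]$ commutes with $b'$. If $m \geq n$, this is \eqref{yn}. If $m < n$, then \eqref{yn} shows that $c' = [z,b']$ commutes with $z$ and with $b$. Hence $z^{-1} b' z = c'^{-1} b'$ commutes with $b$. So $b'$ commutes with $z b z^{-1}$, and therefore with $[z,b]$.

Now let $U$ be the subgroup of $Q_2$ generated by all translates of letters. We have shown that $[z,b]$ is central in $U$ for each generator $b$ of $B_0$. Thus $z$ commutes with $B_0$ modulo the center of $U$. Conjugating by powers of $x$ gives (ii).

\medskip
\noindent \textit{The group $Q_3$.} The arrow from $Q_2$ gives (i) and (ii). Applying $\theta^j$ to $[z,e_r] = [z,e'_r]$ gives (iii).

\medskip
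\noindent \textit{The group $Q_4$.} The arrow from $Q_3$ sends $z$ to $z$ and $e_0$ to $e$, which gives (i) and (ii). It takes the relations (iii) of $Q_3$ to the relations $[z, v_{e,n}] = [z, v_{e,T(n)}]$ for all $n \geq 0$.

\medskip
So $G$ is finitely presented. The word problems of $W_0$ and $W_1$ are solvable, and so are those of $W_2$ and $W_3$, whose equivalence relations are decidable. By \eqref{detect} and the remark following it, the word problem of $W_4$ is equivalent to $\sim_T$. Lemmas \ref{wp-lem} and \ref{machine-lem} finish the proof.
\end{proof}

\section{A smooth action on $\R^4$} \label{smooth-sec}

In this section we prove the following, and deduce Theorem \ref{main-thm}.

\begin{proposition} \label{action-prop}
If $D$ is large enough, the group $G$ of Construction \ref{system-con} embeds in $\Diff^\infty_c((0,1) \times S^3)$.
\end{proposition}

The group $F$ will act on the first factor, and the labels will act on the fibers $\{t\} \times S^3$. We begin by choosing $D$ so that the labels decay.

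For $a = \sum a_n x^n \in R$, put $\|a\| = \sum 2^{|n|} |a_n|$. Give $R^S$ the sum of the norms of the coordinates, give $B/\Lambda$ the quotient seminorm, and put $\|c\| = \sum 2^{|i|} \|c_i\|$ for $c \in C$. On $R^S$ and on $C$ we have $\|a v\| \leq \|a\| \|v\|$ for $a \in R$. Finally, put $\|(a,b,c)\| = \|a\| + \|b\| + \|c\|$. This defines $\|\nu\|$ for every $\nu \in N_i$.

Each arrow and each $\theta$ is either $R$-linear on a free module of finite rank, or induced by such a map. So it multiplies $\| \cdot \|$ by at most a constant. Conjugation by $d_2^{-1}$ multiplies $\| \cdot \|$ by at most $1/2$. We fix $D$ large enough that $\|\varphi_0 \nu\| \leq \frac12 \|\nu\|$ for all $\nu$. At most three arrows can be composed, and the other maps $\varphi_j$ with $j \geq 1$ kill $N_i$. Hence there is a constant $C_0$ such that, for all $\nu \in N_i$, all words $w$ and all $1 \leq j \leq 5$,
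\begin{equation} \label{decay}
\|\psi_j \varphi_w \nu\| \leq C_0\, 2^{-|w|} \|\nu\|, \quad \text{and } \varphi_w \nu = 1 \text{ if $w$ has more than three nonzero digits.}
\end{equation}

\subsection{The fiber}

Let $H = \R^3$ be the Heisenberg group, with multiplication
$$(a,b,c)(a',b',c') = (a+a',\ b+b',\ c+c'+ab').$$
For $r \in \R$, the map $\delta_r(a,b,c) = (ra, rb, r^2c)$ is an endomorphism of $H$. Let $\cS$ be the group of maps $\Phi: \R \to H$ whose coordinates are Schwartz functions, under pointwise multiplication. The group $\R^2$ acts on $\cS$ by
$$((t_1,t_2)\Phi)(\sigma) = \delta_{e^{t_2}} \Phi(\sigma - t_1).$$
We regard $A$ as a subgroup of $\R^2$, by $x = (1,0)$ and $d_p = (0, \log p)$.

Call a family $(\Phi_t, \mu_t) \in \cS \rtimes \R^2$, $t \in [0,1]$, \emph{smooth} if $\mu_t$ is smooth in $t$, and $\Phi_t(\sigma)$ is smooth in $(t,\sigma)$, with derivatives of all orders decaying faster than any power of $|\sigma|$, uniformly in $t$. Smooth families form a group.

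\begin{lemma} \label{fiber-lem}
The group $\cS \rtimes \R^2$ acts faithfully on $S^3$, in such a way that each smooth family defines a smooth map $[0,1] \times S^3 \to S^3$.
\end{lemma}

The idea is to flatten an action on Euclidean space at infinity. For the affine group of the line, this is done in \cite[Lemma 3.3]{LM}.

\begin{proof}
The group $H$ acts on the plane by $(a,b,c)(u,v) = (u+b,\ v+au+c)$. The flow $\Delta^t(u,v) = (e^t u, e^{2t} v)$ normalizes this action, and induces $\delta_{e^t}$ on $H$. Away from the origin, write $(u,v) = (e^\rho \cos \omega, e^{2\rho} \sin \omega)$. The flow $\Delta$ is generated by $\partial_\rho$. By homogeneity, each of the generators $\partial_u$, $u\partial_v$, $\partial_v$ of the action of $H$ is $e^{-\rho}$ or $e^{-2\rho}$ times a vector field independent of $\rho$.

Identify the plane with the interior of the closed unit disc $\D$, by a diffeomorphism which for large $\rho$ sends $(\rho, \omega)$ to the point with polar coordinates $(1-r, \omega)$, where $r = 1/\log \rho$. Then $\partial_\rho = -r^2 e^{-1/r} \partial_r$ and $e^{-\rho} = \exp(-e^{1/r})$. So all four vector fields extend smoothly by zero. We obtain a smooth action of $H$ and $\Delta$ on $\R^2$, supported on $\D$.

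Similarly, let $\kappa: \R \to (-1,1)$ be an increasing diffeomorphism with $\kappa(\sigma) = \pm(1 - 1/\log |\sigma|)$ for large $|\sigma|$. It conjugates the translation flow to a flow $\Xi^t$ that extends smoothly to $\R$ by the identity. Each derivative of $\kappa^{-1}$ at $\kappa(\sigma)$ grows at most polynomially in $\sigma$. So for a smooth family, the map $(t,\xi) \mapsto \Phi_t(\kappa^{-1}\xi)$, extended by the identity element for $|\xi| \geq 1$, is smooth.

Choose compactly supported smooth functions $\beta_1$ on $\R$ and $\beta_2$ on $\R^2$, equal to $1$ on $[-1,1]$ and on $\D$ respectively. Let $\Phi$, $(t,0)$ and $(0,t)$ act on $\R \times \R^2$ by sending $(\xi, y)$ to
$$(\xi,\ \Phi(\kappa^{-1}\xi)\, y), \qquad (\Xi^{t\beta_2(y)} \xi,\ y), \qquad (\xi,\ \Delta^{t\beta_1(\xi)} y)$$
respectively. These maps preserve $[-1,1] \times \D$, where they define a faithful action of $\cS \rtimes \R^2$. Where $|\xi| > 1$ only the last of them is nontrivial, and where $y \notin \D$ only the second is. So they define an action on $\R^3$ supported on a fixed compact set, and this extends to $S^3$.
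\end{proof}

Next we represent the groups $N_i$ in $\cS$. This is the only step that is not effective.

\begin{lemma} \label{label-lem}
Let $N \rtimes A$ be of abelian or Heisenberg type. There are $A$-equivariant homomorphisms $\lambda_\tau : N \to \cS$, for $\tau \in [0,1]$, such that
\begin{enumerate}
\item $\lambda_\tau$ is trivial for $\tau \notin [\frac13, \frac23]$, and $\bigcap_\tau \ker \lambda_\tau = \{1\}$;
\item $\lambda_\tau(\nu)(\sigma)$ is smooth in $(\tau, \sigma)$, and its derivatives of order at most $r$ are bounded by $C_r 2^{-|\sigma|} \|\nu\|$, where $C_r$ does not depend on $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find homomorphisms $\pi_1, \pi_2, \ldots : N \to H$ satisfying
\begin{equation} \label{pi}
\pi_m(d_p \nu) = \delta_p \pi_m(\nu), \qquad |\pi_m(x^{-i}\nu)| \leq 2^{-|i|} \|\nu\| \quad (i \in \Z),
\end{equation}
and such that $\nu = 1$ whenever all the $\pi_m(x^{-i}\nu)$ are trivial. Here $|\cdot|$ is the maximum norm on $\R^3$. In the abelian case, for each letter $s$ take the coefficient of $x^0 s$. Place it in the first coordinate of $H$ if $s$ has weight $1$, and in the third if it has weight $2$.

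In the Heisenberg case, consider the following countably many $k$-linear forms $g : B \to \R$. For each class of $\sim$, take the form equal to $1$ on the $v_{s,n}$ with $(s,n)$ in the class, and to $0$ on the other basis vectors. For each $s \in S$ and $n < 0$, take $2^n$ times the coefficient of $x^n s$. These forms vanish on $\Lambda$ and separate the points of $B/\Lambda$. Because $v_{s,n} = 2^n x^n s$, they all satisfy $|g(x^n s)| \leq 2^{-|n|}$. For each $g$, put
$$\pi(a,b,c) = (a_0,\ g(b),\ g(c_0)).$$
This is a homomorphism, since $\langle a, b' \rangle_0 = a_0 b'$. The estimate in \eqref{pi} follows from the definition of $\|\cdot\|$, using $2^{-|n-i|} \leq 2^{-|i|} 2^{|n|}$ for the second coordinate. If all the $\pi(x^{-i}\nu)$ vanish, then so do all $a_i$ and all $c_i$. So does $b$, since each of its coefficients can be shifted to a negative position.

Now choose nonzero smooth functions $\chi_m$ with pairwise disjoint supports in $(\frac13, \frac23)$, and with $\|\chi_m\|_{C^m} \leq 2^{-m}$. Choose also a smooth function $\eta$ supported in $(-\frac12, \frac12)$, with $\eta(0) = 1$. Set
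$$\lambda_\tau(\nu)(\sigma) = \prod_{m \geq 1,\ i \in \Z} \delta_{\chi_m(\tau) \eta(\sigma - i)}\, \pi_m(x^{-i} \nu).$$
For given $(\tau, \sigma)$, at most one of the numbers $\chi_m(\tau)\eta(\sigma-i)$ is nonzero. So $\lambda_\tau$ is a homomorphism, and in coordinates the product is a sum. Equivariance and the two stated properties now follow from the properties of the $\pi_m$.
\end{proof}

\subsection{The base}

We need a smooth action of $F$ in which every point of $X$ is blown up to an interval. This is a version of the construction of Ghys and Sergiescu \cite{GS}, with an added estimate.

\begin{lemma} \label{base-lem}
There is an embedding $f \mapsto \bar f$ of $F$ in $\Diff^\infty_c((0,1))$, and there are diffeomorphisms $h_p$, $p \in X$, from $[0,1]$ onto pairwise disjoint intervals $Z_p \subset (0,1)$, with the following properties.
\begin{enumerate}
\item $\bar f \circ h_p = h_{f(p)}$.
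\item For fixed $r$ and $l$, we have $\|h_{p_v}^{-1}\|_{C^r} \leq e^{o(|v|)}$, as $v$ ranges over the words with at most $l$ nonzero digits that end in a nonzero digit.
\item Let $\mathcal{A}$ be the group of functions $X \to A$ generated by those that are constant on one place and zero elsewhere. There is an $F$-equivariant homomorphism $\mu \mapsto \bar\mu$ from $\mathcal{A}$ to $C^\infty_c((0,1), \R^2)$ such that $\bar\mu = \mu(p)$ on $h_p([\frac13, \frac23])$ for all $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide $[0,1]$ into eleven consecutive closed intervals $J_0, Z_1, J_1, \dots, Z_5, J_5$. Choose increasing diffeomorphisms $g_j : [0,1] \to J_j$ and $h_j : [0,1] \to Z_j$ that are translations near both endpoints. Arrange that, for some $\varepsilon > 0$, we have $g_0(t) = t$ for $t \leq \varepsilon$ and $g_0(t) < t$ for $t > \varepsilon$. For $u = j_1 \dots j_n$, put $g_u = g_{j_1} \circ \dots \circ g_{j_n}$ and $J_u = g_u([0,1])$. For $p = p_{uj}$ with $j \geq 1$, put $h_p = g_u \circ h_j$.

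A finite subdivision of $[0,1]$ into intervals $I_u$ gives a subdivision into the corresponding intervals $J_u$, together with the intervals $Z_p$ for the division points $p$. Given $f \in F$, choose the subdivision so that $f$ maps each $I_u$ affinely onto some $I_v$. Define $\bar f = g_v g_u^{-1}$ on $J_u$, and $\bar f = h_{f(p)} h_p^{-1}$ on $Z_p$. These pieces fit together and are translations near their endpoints. So $\bar f$ is a diffeomorphism, equal to the identity near $0$ and $1$. It is unchanged when the subdivision is refined. This gives property 1 and shows that $f \mapsto \bar f$ is a homomorphism, which is injective by property 1.

For property 2, note that $g_0^n(t) \to \min(t, \varepsilon)$ uniformly, so $\log g_0' \circ g_0^n \to 0$ uniformly. Hence
$$\log (g_0^n)' = \sum_{m<n} \log g_0' \circ g_0^m = o(n).$$
Differentiating the first equality $r$ times bounds the derivative of order $r+1$ of $g_0^n$ by a polynomial in $n$ and in the $C^r$ norms of the $g_0^m$, $m \leq n$. By induction, all derivatives of $g_0^n$ are bounded by $e^{o(n)}$. So is $1/(g_0^n)'$, and hence so are all derivatives of the inverse of $g_0^n$. The map $h_{p_v}$ is a composition of at most $l$ powers of $g_0$ and at most $l$ maps from a fixed finite list, and property 2 follows.

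For property 3, take a smooth partition of unity $\zeta_- + \zeta_0 + \zeta_+ = 1$ on $[0,1]$, with $\zeta_- = 1$ near $0$, with $\zeta_0 = 1$ on $[\frac13, \frac23]$, and with $\zeta_+ = 1$ near $1$. Given $\mu \in \mathcal{A}$, choose a subdivision such that $\mu$ is constant on each $I_u$. Let $\bar\mu$ take the same constant value on $J_u$. At a division point $p$, where $\mu$ has one-sided limits $\mu(p^\pm)$, put
$$\bar\mu \circ h_p = \mu(p^-)\, \zeta_- + \mu(p)\, \zeta_0 + \mu(p^+)\, \zeta_+.$$
The result is smooth, vanishes near $0$ and $1$, and is unchanged by refinement. It is therefore additive and equivariant.
\end{proof}

\subsection{Assembling the action}

\begin{proof}[Proof of Proposition \ref{action-prop}]
Fix homomorphisms $\lambda_\tau$ as in Lemma \ref{label-lem} for each of the five groups. Given $\ell \in L$, write $\ell(p) = \nu(p) \mu(p)$, with $\nu(p) \in N_i$ and $\mu(p) \in A$. All the maps of the system commute with the projections onto $A$, so $\mu \in \mathcal{A}$. For $t \in [0,1]$, define $\ell_t = (\Phi_t, \bar\mu(t)) \in \cS \rtimes \R^2$, where
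$$\Phi_t = \lambda_\tau(\nu(p)) \ \text{ if } t = h_p(\tau), \qquad \Phi_t = 1 \ \text{ if $t$ lies in no } Z_p.$$

For each $t$, the map $\ell \mapsto \ell_t$ is a homomorphism. If $t = h_p(\tau)$ with $\tau \in [\frac13, \frac23]$, this holds because $\bar\mu(t) = \mu(p)$ and $\lambda_\tau$ is $A$-equivariant. For all other $t$, it holds because $\Phi_t = 1$. Since $F$ preserves types, Lemma \ref{base-lem} gives $(f \ell f^{-1})_{\bar f(t)} = \ell_t$. So $G$ acts on $(0,1) \times S^3$ by bijections, through the formulas
$$\ell(t, y) = (t,\ \ell_t\, y), \qquad f(t,y) = (\bar f(t),\ y).$$

This action is faithful. Indeed, if $\ell f$ acts trivially, then $f = 1$, and $\ell_t = 1$ for all $t$ by Lemma \ref{fiber-lem}. Taking $t \in h_p([\frac13, \frac23])$ shows that $\mu(p)$ and all the $\lambda_\tau(\nu(p))$ are trivial. So $\ell(p) = 1$ for every $p$. Also, every element of $G$ acts trivially for $t$ near $0$ and $1$, since the closure of a place lies in $(0,1)$.

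To prove that $G$ acts by diffeomorphisms, it suffices by Lemma \ref{fiber-lem} to check that the family $\ell_t$ is smooth for $\ell$ in a generating set of $L$. If $\ell = \gamma[\alpha]$, with $\gamma \in A$ or with $\alpha$ a point, this is immediate from Lemmas \ref{label-lem} and \ref{base-lem}. The remaining case is $\ell = \nu[I_u]$ with $\nu \in N_i$. Here $\bar\mu = 0$, and in coordinates
$$\Phi_t(\sigma) = \sum_{w} \sum_{j=1}^5 \lambda_{\tau}(\psi_j \varphi_w \nu)(\sigma), \qquad \tau = h_{p_{uwj}}^{-1}(t),$$
where each term is extended smoothly by zero outside $Z_{p_{uwj}}$. By \eqref{decay}, there are $O(n^3)$ nonzero terms with $|w| = n$, and for these the word $uwj$ has a bounded number of nonzero digits. By \eqref{decay}, Lemmas \ref{label-lem} and \ref{base-lem}, and the chain rule, the derivatives of order at most $r$ of such a term are bounded by
$$e^{o(n)}\, 2^{-n}\, 2^{-|\sigma|}\, \|\nu\|.$$
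The series therefore converges with all its derivatives, and each derivative of the sum is $O(2^{-|\sigma|})$ uniformly in $t$. So the family is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Let $G$ be the group of Construction \ref{system-con}, with $D$ as above. By Proposition \ref{system-prop}, it is finitely presented and its word problem is Turing equivalent to $E$. As $(0,1) \times S^3$ is diffeomorphic to an open subset of $\R^4$, Proposition \ref{action-prop} embeds $G$ in $\Diff^\infty_c(\R^4)$. For $n > 4$, let $G$ act on the first factor of $\R^4 \times S^{n-4}$, which is diffeomorphic to an open subset of $\R^n$. Thus $G$ embeds in $\Diff^\infty_c(\R^n)$ for all $n \geq 4$, and hence, using a chart, in $\Diff^\infty_c(M)$.
\end{proof}

\section{Further questions}

Our construction uses one dimension for the group $F$, one for the shift $x$, and two for the Heisenberg group and its dilations. We do not see how to make two of these share a coordinate.

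\begin{question}
Does $\Diff^\infty(M)$ contain a finitely presented group with unsolvable word problem when $M$ is compact of dimension $1$, $2$ or $3$? In particular, does $\Diff^\infty(S^1)$?
\end{question}

The action that we built has wandering open sets, and many of its elements are the identity on an open set. It therefore preserves no volume form and no real analytic structure.

\begin{question}
Is the word problem solvable for finitely presented groups of volume preserving, or of real analytic, diffeomorphisms of a compact manifold?
\end{question}

Finally, Proposition \ref{fp-prop} serves as a substitute for Higman's embedding theorem, but we obtain smooth actions from it only for rather special groups.

\begin{question}
Suppose that a finitely generated, recursively presented group acts faithfully and smoothly on a compact manifold. Does it embed in a finitely presented group with the same property?
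\end{question}

\begin{thebibliography}{99}

\bibitem{Abels} H. Abels, \emph{Finite presentability of $S$-arithmetic groups. Compact presentability of solvable groups}. Lecture Notes in Math. 1261, Springer, 1987.

\bibitem{Avila} A. Avila, \emph{Distortion elements in $\Diff^\infty(\R/\Z)$}. arXiv:0808.2334.

\bibitem{Bartholdi} L. Bartholdi, \emph{Endomorphic presentations of branch groups}. J. Algebra 268 (2003).

\bibitem{Baumslag} G. Baumslag, \emph{A finitely presented metabelian group with a free abelian derived group of infinite rank}. Proc. Amer. Math. Soc. 35 (1972).

\bibitem{BS} R. Bieri, R. Strebel, \emph{On groups of PL-homeomorphisms of the real line}. Math. Surveys Monogr. 215, Amer. Math. Soc., 2016.

\bibitem{BG} V. Bludov, A. Glass, \emph{Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup}. Proc. London Math. Soc. 99 (2009).

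\bibitem{Boone} W. Boone, \emph{The word problem}. Ann. of Math. 70 (1959).

\bibitem{Bridson} M. Bridson, \emph{On the subgroups of right-angled Artin groups and mapping class groups}. Math. Res. Lett. 20 (2013).

\bibitem{Brown} K. Brown, \emph{Finiteness properties of groups}. J. Pure Appl. Algebra 44 (1987).

\bibitem{Conway} J. Conway, \emph{Unpredictable iterations}. Proceedings of the Number Theory Conference, Univ. of Colorado, Boulder, 1972.

\bibitem{Cornulier} Y. Cornulier, \emph{Sofic profile and computability of Cremona groups}. Michigan Math. J. 62 (2013).

\bibitem{Fisher} D. Fisher, \emph{Groups acting on manifolds: around the Zimmer program}. In \emph{Geometry, rigidity, and group actions}, Univ. of Chicago Press, 2011.

\bibitem{GS} \'E. Ghys, V. Sergiescu, \emph{Sur un groupe remarquable de diff\'eomorphismes du cercle}. Comment. Math. Helv. 62 (1987).

\bibitem{Kapovich} M. Kapovich, \emph{RAAGs in Ham}. Geom. Funct. Anal. 22 (2012).

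\bibitem{Kh} O. Kharlampovich, \emph{A finitely presented solvable group with unsolvable word problem}. Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981).

\bibitem{KK} S. Kim, T. Koberda, \emph{Anti-trees and right-angled Artin subgroups of braid groups}. Geom. Topol. 19 (2015).

\bibitem{LM} F. Le Roux, K. Mann, \emph{Strong distortion in transformation groups}. Bull. London Math. Soc. 50 (2018); arXiv:1610.06720.

\bibitem{MR} A. Meyer, D. Ritchie, \emph{The complexity of loop programs}. Proceedings of the 22nd ACM National Conference, 1967.

\bibitem{Minsky} M. Minsky, \emph{Computation: finite and infinite machines}. Prentice-Hall, 1967.

\bibitem{Nek} V. Nekrashevych, \emph{Cuntz--Pimsner algebras of group actions}. J. Operator Theory 52 (2004).

\bibitem{Novikov} P. Novikov, \emph{On the algorithmic unsolvability of the word problem in group theory}. Trudy Mat. Inst. Steklov. 44 (1955).

\bibitem{Rabin} M. Rabin, \emph{Computable algebra, general theory and theory of computable fields}. Trans. Amer. Math. Soc. 95 (1960).

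\bibitem{Rover} C. R\"over, \emph{Constructing finitely presented simple groups that contain Grigorchuk groups}. J. Algebra 220 (1999).

\bibitem{Scott} E. Scott, \emph{A construction which can be used to produce finitely presented infinite simple groups}. J. Algebra 90 (1984).

\end{thebibliography}

\end{document}
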